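\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fbar}{\overline{\mathbb{F}}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newcommand{\step}[2]{\par\medbreak\noindent\textbf{Step #1.} \textit{#2}\par\smallskip}
\renewcommand{\thesubsection}{\thesection\Alph{subsection}}

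\begin{document}

\title{Bounded generation, linearity, and the congruence subgroup property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a residually finite group that is a product of finitely many cyclic subgroups, and assume that no subgroup of finite index maps onto $\Z$. We prove that $\Gamma$ is linear over $\Q$ and has the congruence subgroup property: a subgroup of finite index is Zariski-dense in a simply connected $\Q$-group, and its profinite completion is the product of its $p$-adic closures. The proof uses only the finite quotients of $\Gamma$. As an application, bounded generation of the profinite completion of a higher rank $S$-arithmetic group implies that the congruence kernel is finite, without assuming the Margulis--Platonov conjecture.
\end{abstract}

\maketitle

\section{Introduction and statement of the results}\label{S:Intro}

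Let $\Gamma$ be an abstract group, with profinite completion $\widehat\Gamma$. One says that $\Gamma$ is \emph{boundedly generated} if
$$
\Gamma=\langle\gamma_1\rangle\cdots\langle\gamma_k\rangle
$$
for some $\gamma_1,\ldots,\gamma_k\in\Gamma$. For a profinite group, the cyclic factors are replaced by their closures. The group $\Gamma$ has \emph{property} (Fab) if each of its subgroups of finite index has finite abelianization. This holds, for example, for Kazhdan groups and for irreducible lattices of higher rank. Our main result is the following.

\begin{thm}\label{T:1}
Every residually finite boundedly generated group with property \textup{(Fab)} is isomorphic to a subgroup of\/ $\GL_n(\Z[1/N])$ for some $n$ and $N$.
\end{thm}

In particular, there are only countably many such groups, and each is virtually torsion-free and has solvable word problem. We will derive Theorem~\ref{T:1} from a description of the profinite completion. A connected perfect algebraic group in characteristic zero is a semidirect product $\bU\rtimes\bL$ of a unipotent group and a semisimple group, and it is called \emph{simply connected} if $\bL$ is.

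\begin{thm}\label{T:2}
For a finitely generated group $\Gamma$ with property \textup{(Fab)}, the following conditions are equivalent.
\begin{enumerate}
\item\label{T:2-BG} The profinite group $\widehat\Gamma$ is boundedly generated.
\item\label{T:2-E} There is $k$ such that every finite quotient $X$ of\/ $\Gamma$ contains an element of order at least $|X|^{1/k}$.
\item\label{T:2-CSP} There are a subgroup $\Delta\subset\Gamma$ of finite index, a connected perfect simply connected $\Q$-group $\bH$, and a homomorphism $\rho\colon\Delta\to\bH(\Q)$ with Zariski-dense image that induces an isomorphism
$$
\widehat\Delta\;\simeq\;\prod_p\Delta_p .
$$
Here $\Delta_p=\bH(\Z_p)$ for almost all primes $p$, and for each remaining $p$ the group $\Delta_p$ is a compact open subgroup of\/ $\bH_p(\Q_p)$ for some quotient $\bH_p$ of\/ $\bH_{\Q_p}$.
\item\label{T:2-adelic} The group $\widehat\Gamma$ is isomorphic to a closed subgroup of\/ $\GL_n(\widehat\Z)$ for some $n$.
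\end{enumerate}
If these conditions hold, then the image of\/ $\Gamma$ in $\widehat\Gamma$ is linear over $\Q$.
\end{thm}

Condition (\ref{T:2-CSP}) is a congruence subgroup property for a group that was not assumed to be arithmetic, or even linear. For arithmetic groups it gives the classical property.

\begin{cor}\label{C:CSP}
Let $\bG$ be an absolutely almost simple simply connected group over a number field $K$, and let $S$ be a finite set of places containing the archimedean ones. Assume that $\sum_{v\in S}\operatorname{rk}_{K_v}\bG\ge2$ and that $\bG$ is $K_v$-isotropic for every nonarchimedean $v\in S$. If the profinite completion of\/ $\bG(\cO_S)$ is boundedly generated, then the $S$-congruence kernel of\/ $\bG$ is finite.
\end{cor}

We now describe the earlier work. The main examples of boundedly generated groups are arithmetic. Carter and Keller \cite{CK} treated $\SL_n$, $n\ge3$, over rings of algebraic integers, and Tavgen' \cite{Tav} treated the other Chevalley groups of higher rank. For $\SL_2$ over rings of $S$-integers with infinitely many units, see Morgan, Rapinchuk and Sury \cite{MRS}, and the recent paper of Kunyavski\u{\i}, Morris and Rapinchuk \cite{KMR}, where seven elementary matrices are shown to suffice.

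Much of the interest in the property comes from the opposite direction: it forces a group to behave like an arithmetic group of higher rank. Rapinchuk \cite{Rap} proved that a boundedly generated group with (Fab) has finitely many irreducible complex representations in each degree. Platonov and Rapinchuk \cite{PR} and Lubotzky \cite{Lub} proved Corollary~\ref{C:CSP} under the additional assumption that $\bG(K)$ satisfies the Margulis--Platonov conjecture. Their arguments use the arithmetic structure of the group. For abstract groups, Ab\'ert, Lubotzky and Pyber \cite{ALP} showed that a boundedly generated linear group in positive characteristic is virtually abelian. They used this to extend Rapinchuk's theorem to all fields and to obtain a structure theorem for the profinite completion of a boundedly generated group with (Fab). Pyber and Segal \cite{PS} proved that a boundedly generated group is linear if it is residually \emph{finite soluble}, and that every infinite residually finite boundedly generated group has an infinite linear \emph{quotient}. The papers \cite{ALP} and \cite{PS} are the closest predecessors of this one. The implication (\ref{T:2-adelic})$\Rightarrow$(\ref{T:2-BG}) in Theorem~\ref{T:2} is due to Liebeck and Pyber \cite{LP}.

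This work left open whether every residually finite boundedly generated group is linear. Theorem~\ref{T:1} answers the question for groups with (Fab). We do not settle it for groups that virtually map onto $\Z$; see \S\ref{SS:Fab}. The difficulty in Theorem~\ref{T:1} lies in the Frattini subgroup of $\widehat\Gamma$. A priori, it could contain chief factors at infinitely many primes that no linear representation detects. We rule this out by showing that such factors have bounded dimension, and that for large $p$ every extension of $\bH(\Z_p)$ by a simple module of bounded dimension is detected by a representation of bounded degree (Theorem~\ref{T:ext}).

The paper is organized as follows. Section~\ref{S:prelim} fixes notation and lists the results we quote, and Section~\ref{S:hyp} comments on the hypotheses. Section~\ref{S:reps} constructs $\bH$ and shows that it controls all representations of bounded degree. Section~\ref{S:chief} studies chief factors, using the classification of finite simple groups. These two sections overlap in content with \cite{Rap,ALP,BLMM,PS}, and we include proofs because our hypothesis is only condition (\ref{T:2-E}). Section~\ref{S:main} proves the main results assuming Theorem~\ref{T:ext}, which is proved in Section~\ref{S:ext}.

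\section{Notations and preliminary facts}\label{S:prelim}

\subsection{Notations}
For a finite group $X$, we let $m(X)$ be the largest order of an element of $X$. We say that $\Gamma$ has \emph{property} (E) if, for some $k$,
$$
|X|\le m(X)^k\quad\text{for every finite quotient $X$ of $\Gamma$.}
$$
This is condition (\ref{T:2-E}) of Theorem~\ref{T:2}. It clearly holds if $\Gamma$ or $\widehat\Gamma$ is boundedly generated.

Subgroups of profinite groups are closed, and their representations, homology and cohomology are continuous. We write $\Phi(G)$ for the Frattini subgroup, which is pronilpotent, and $G^n$ for the subgroup generated by the $n$-th powers. We let $O^p(G)$ be the smallest normal subgroup with pro-$p$ quotient. A normal pro-$p$ subgroup acts trivially on every simple module in characteristic $p$; this will be used without comment.

\subsection{Quoted results}\label{SS:facts}
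\begin{enumerate}
\item[(i)] A finitely generated pro-$p$ group $P$ with $[P:P^{p^i}]\le p^{ki}$ for all $i$ is $p$-adic analytic, and every compact $p$-adic analytic group embeds in some $\GL_n(\Z_p)$ \cite{DDMS}. If $P$ is uniform of dimension $h$, then $\dim H_j(P,\F_p)=\binom hj$ \cite{Laz}.

\item[(ii)] (Strong approximation, \cite[Theorem 5.4]{Nori}; see also \cite{Weis}.) If $\bH$ is a connected perfect simply connected $\Q$-group, then a finitely generated Zariski-dense subgroup of $\bH(\Z[1/N])$ has open closure in $\prod_{p\nmid N}\bH(\Z_p)$.

\item[(iii)] Let $T$ be a nonabelian finite simple group. Then $|\Aut T|\le|T|^2$. If $T$ is of Lie type, then the quotient of $\Aut T$ by the inner-diagonal automorphisms has a cyclic subgroup of index at most $6$. If $\bL$ is semisimple and simply connected over $\F_q$, where $q\ge5$ is prime, then $\bL(\F_q)$ is a direct product of quasisimple groups with trivial Schur multiplier. See \cite{GLS}.

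\item[(iv)] A simple group of Lie type in characteristic $\ell\ge5$ has no nontrivial projective representation of degree less than $(\ell-1)/2$ in any other characteristic \cite{LS}.

\item[(v)] For each $a$ there is $c$ such that every irreducible subgroup of $\GL_n(\F_p)$ with no section isomorphic to the alternating group $A_a$ has order at most $p^{cn}$ \cite{BCP}. Also, $m(S_b)=e^{o(b)}$ by a classical theorem of Landau.

\item[(vi)] (P.~Hall, see \cite[\S III.10]{Hup}.) A finite $p$-group $P$ with $[P:P^p]<p^p$ is regular, and therefore every element of $P^p$ is a $p$-th power.

\item[(vii)] (Jennings, see \cite{DDMS}.) Let $P$ be a finite group of exponent $p$ and class less than $j$, and let $J$ be the augmentation ideal of $\F_p[P]$. Then $P$ acts faithfully on $\F_p[P]/J^j$ by left multiplication.

\item[(viii)] (Lazard correspondence, see \cite{Khu}.) The Baker--Campbell--Hausdorff formula gives an equivalence between Lie rings of $p$-power order and class less than $p$, and finite $p$-groups of class less than $p$.
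\end{enumerate}

\begin{lemma}\label{L:E}
Let $\Gamma$ be finitely generated and have property \textup{(E)} with exponent $k$.
\begin{enumerate}
\item[(a)] Every subgroup of finite index has property \textup{(E)}.
\item[(b)] If $M$ is a normal subgroup of exponent $p$ in a finite quotient $X$ of\/ $\Gamma$, then $|M|\le\bigl(p\cdot m(X/M)\bigr)^k$.
\item[(c)] Every pro-$p$ quotient of $\widehat\Gamma$ is $p$-adic analytic, and every $p$-adic analytic quotient of $\widehat\Gamma$ has dimension at most $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $[\Gamma:\Delta]=j$, let $Y=\Delta/D$ be finite, and let $X$ be the quotient of $\Gamma$ by the normal core of $D$. Then $X$ has a normal subgroup of index at most $j!$ that embeds in $Y^j$. So $|Y|\le|X|\le(j!\,m(Y)^j)^k$, which gives (a). Part (b) holds because $m(X)\le p\cdot m(X/M)$. The first assertion of (c) follows from \ref{SS:facts}(i). For the second, let $U$ be a uniform open normal subgroup of an analytic quotient $P$ of dimension $h$. Then $P/U^{p^i}$ has order at least $p^{hi}$, and its elements have order at most $[P:U]\,p^i$. Letting $i\to\infty$ gives $h\le k$.
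\end{proof}

\section{On the hypotheses of Theorems \ref{T:1} and \ref{T:2}}\label{S:hyp}

\subsection{Residual finiteness and discreteness}
Residual finiteness cannot be omitted from Theorem~\ref{T:1}. For $g\ge2$, the preimage of $\Sp_{2g}(\Z)$ in the universal cover of $\Sp_{2g}(\mathbb R)$ is boundedly generated, since it is a cyclic extension of a boundedly generated group. By Deligne's theorem \cite{Del}, its centre has finite image in its profinite completion. So it has (Fab) and is not linear.

In Theorem~\ref{T:2}, the completion $\widehat\Gamma$ cannot be replaced by an arbitrary finitely generated profinite group (compare \cite{ALP}). Indeed, let $T$ and $U$ be the diagonal and upper unitriangular subgroups of $\SL_2(\F_{2^r})$, $r\ge2$, and let $1\ne u\in U$. The set $T\cdot uTu^{-1}$ contains all elements of $U$ but one, so $\SL_2(\F_{2^r})$ is a product of $16$ conjugates of $T$. For prime $r$ the orders $2^r-1$ are pairwise coprime. Hence $\prod_{r\text{ prime}}\SL_2(\F_{2^r})$ is boundedly generated. Its open subgroups have finite abelianization, but by Jordan's theorem it does not embed in any $\GL_n(\widehat\Z)$.

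\subsection{The role of (Fab)}\label{SS:Fab}
The essential use of (Fab) is to bound groups of field automorphisms in Lemmas \ref{L:nonab} and \ref{L:ab}. The groups $\mathrm{A\Gamma L}_1(\F_{p^r})$ and $\mathrm{P\Gamma L}_2(\F_{p^r})$ satisfy $|X|\le m(X)^k$ with an absolute constant $k$, but they do not have faithful representations of bounded degree. Property (Fab) excludes them as quotients when $r$ is large. We do not know how to exclude them for an arbitrary boundedly generated group.

\section{Linear representations}\label{S:reps}

In Sections \ref{S:reps}--\ref{S:main}, $\Gamma$ is a finitely generated group with properties (Fab) and (E).

\subsection{Positive characteristic}
For boundedly generated groups, the next statement follows from \cite{ALP}.

\begin{prop}\label{P:charp}
Every representation of\/ $\Gamma$ over a field of characteristic $p>0$ has finite image.
\end{prop}

\begin{proof}
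The matrix entries generate a finitely generated domain, and such a domain embeds in $\F_q[[t]]$ for some power $q$ of $p$. Let $v$ be the $t$-adic valuation on matrices. The image of $\Gamma$ has a subgroup $\Delta\subset1+tM_d(\F_q[[t]])$ of finite index whose Zariski closure is connected. Modulo $t^n$, the group $\Delta$ has exponent less than $pn$, so its order is $n^{O(1)}$ by Lemma~\ref{L:E}(a). Therefore
\begin{equation}\label{E:levels}
\text{$v(x-1)$, for $x\in\Delta$, takes only $O(\log n)$ values below $n$.}
\end{equation}

Fix a power $p^r\ge d$, and let $y$ be the $p^r$-th power of an element of $\Delta$. Then $y$ is diagonalizable over an algebraic closure, so the operator $\theta(z)=yzy^{-1}-z$ on $M_d(\F_q((t)))$ is invertible on its image. Hence there is $c$ such that
$$
v(z)<v(\theta z)\le v(z)+c\qquad\text{for all nonzero $z\in\operatorname{im}\theta$.}
$$
Suppose that some $x_0\in\Delta$ with $v(x_0-1)>c$ does not commute with $y$. Define
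$$
z_j=\theta(x_j),\qquad x_{j+1}=yx_jy^{-1}x_j^{-1}=1+z_jx_j^{-1}.
$$
Then $v(x_{j+1}-1)=v(z_j)>c$, and $z_{j+1}=\theta(z_j)+\theta\bigl(z_j(x_j^{-1}-1)\bigr)$. The last term has valuation greater than $v(z_j)+c$. By induction, $z_j\ne0$ and $v(z_j)<v(z_{j+1})\le v(z_j)+c$ for all $j$. This contradicts (\ref{E:levels}).

Thus $y$ centralizes a subgroup of finite index in $\Delta$, and by connectedness it is central in $\Delta$. So $\Delta/Z(\Delta)$ is a finitely generated linear torsion group, hence is finite. By (Fab), $\Delta$ is finite.
\end{proof}

\subsection{Characteristic zero}

\begin{prop}\label{P:hull}
There are a subgroup $\Gamma_0\subset\Gamma$ of finite index, a connected perfect simply connected $\Q$-group $\bH$, and a homomorphism $\rho\colon\Gamma_0\to\bH(\Q)$ with Zariski-dense image, with the following property. For every representation $\pi$ of a finite-index subgroup of\/ $\Gamma_0$ over a field $K$ of characteristic zero, there is an algebraic representation $r$ of\/ $\bH_K$ such that $\pi=r\circ\rho$ on a subgroup of finite index.

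Moreover, if $K=\Q_p$ and the image of $\pi$ is bounded, then the closure of the image of this subgroup is open in $r(\bH)(\Q_p)$.
\end{prop}

\begin{proof}
Let $\pi$ be a representation in characteristic zero of a finite-index subgroup of $\Gamma$. Let $\mathfrak g$ be the Lie algebra of the Zariski closure of its image, and put $\delta(\pi)=\dim\mathfrak g$. By (Fab), the identity component of this closure is perfect, so $\mathfrak g=[\mathfrak g,\mathfrak g]$.

The ring $A$ generated by the entries of $\pi$ embeds in $\Z_p$ for some $p$ \cite{Cas}. Regard $\pi$ as a representation over $\Z_p$, and let $\mathfrak p\subset\mathfrak g$ be the Lie algebra of the $p$-adic closure of its image. Since $\mathfrak g$ is the algebraic hull of $\mathfrak p$, we have $[\mathfrak p,\mathfrak p]=[\mathfrak g,\mathfrak g]$ \cite[Corollary 7.9]{Bor}. So $\mathfrak p=\mathfrak g$. This argument applies to every bounded $p$-adic representation, and will give the last assertion of the proposition. Applying Lemma~\ref{L:E}(c) to the representation of $\Gamma$ induced from $\pi$, we also get $\delta(\pi)\le k$.

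Choose $\delta(\pi)$ elements whose images under $\pi$ are congruent to $1$ modulo $p^2$ and have linearly independent logarithms. The inclusion $A\to\Z_p$ can be approximated by homomorphisms $A\to\Z_p$ with algebraic values: approximate a transcendence basis by rational numbers, and apply Hensel's Lemma to a primitive element. For a close enough approximation, the logarithms remain independent. Restricting scalars, we obtain a representation $\pi'$ over $\Q$ with $\delta(\pi')\ge\delta(\pi)$.

So the maximum of $\delta$ is attained by a representation $\rho\colon\Gamma_0\to\GL_n(\Q)$. After shrinking $\Gamma_0$, the Zariski closure $\bH$ of its image is connected and perfect. Let $\widetilde\bH$ be the simply connected cover. The cokernel of $\widetilde\bH(\Q)\to\bH(\Q)$ is abelian, so by (Fab) the image of this map contains a finite-index subgroup of $\rho(\Gamma_0)$. The preimage of that subgroup is finitely generated and linear, so it has a torsion-free subgroup of finite index, which maps injectively to $\bH(\Q)$. Thus, after shrinking $\Gamma_0$ again, we may replace $\bH$ by $\widetilde\bH$.

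Now let $\pi$ be as in the statement, and let $\bH'$ be the identity component of the Zariski closure of the image of $(\rho,\pi)$. It maps onto $\bH_K$, and $\dim\bH'\le\dim\bH$ by maximality. So $\bH'\to\bH_K$ is an isogeny, hence an isomorphism, and $\bH'$ is the graph of the required $r$.
\end{proof}

We now replace $\Gamma$ by $\Gamma_0$, so that $\rho$ is defined on all of $\Gamma$. We let $k$ be an exponent for (E), and put
$$
G=\widehat\Gamma,\qquad \bH=\bU\rtimes\bL,\qquad h=\dim\bH .
$$
Fix an integer $N$, divisible by $6$, such that these algebraic groups have smooth models over $\Z[1/N]$, with $\bL$ semisimple and $\bU$ an iterated extension of additive groups, and such that $\rho(\Gamma)\subset\bH(\Z[1/N])$. For $p\nmid N$, the map $\rho$ extends to $G\to\bH(\Z_p)$. The kernel of $\bH(\Z_p)\to\bH(\F_p)$ is uniform of dimension $h$, and the kernel of $\bH(\Z_p)\to\bL(\F_p)$ is a pro-$p$ group.

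\subsection{Representations of bounded degree over finite fields}

\begin{definition}\label{D:adm}
Let $G_0$ be an open normal subgroup of $G$, and let $\Sigma$ be a finite set of primes containing the divisors of $N$. The pair $(G_0,\Sigma)$ is \emph{$d$-admissible} if
\begin{enumerate}
\item $G_0$ maps onto $\prod_{p\notin\Sigma}\bH(\Z_p)$, and
\item every representation of $G$ of degree at most $d$ over $\Fbar_p$ is trivial on $G_0$ if $p\in\Sigma$, and is trivial on the kernel of $G_0\to\bH(\F_p)$ if $p\notin\Sigma$.
\end{enumerate}
\end{definition}

If $(G_0,\Sigma)$ is $d$-admissible and $\Sigma'\supset\Sigma$ is finite, then $(G_0',\Sigma')$ is $d$-admissible, where $G_0'$ is the kernel of $G_0\to\prod_{p\in\Sigma'\setminus\Sigma}\bH(\F_p)$. We call this \emph{enlarging} $\Sigma$.

\begin{prop}\label{P:adm}
A $d$-admissible pair exists for every $d$.
\end{prop}

\begin{proof}
The scheme $\Hom(\Gamma,\GL_d)$ is affine of finite type over $\Z$. Let $\operatorname{Spec}A$ be an integral closed subscheme, and let $\pi\colon\Gamma\to\GL_d(A)$ be its tautological representation.

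If $A$ has positive characteristic, then $\pi$ is trivial on a subgroup of finite index by Proposition~\ref{P:charp}. If $A$ has characteristic zero, then $\pi=r\circ\rho$ on a subgroup $\Gamma_A$ of finite index by Proposition~\ref{P:hull}. The morphism $r$ is defined over $A[1/a]$ for some nonzero $a\in NA$. So each $\Fbar_p$-point of $\operatorname{Spec}A[1/a]$ has $p\nmid N$, and the corresponding representation is trivial on the kernel of $\Gamma_A\to\bH(\F_p)$.

By Noetherian induction, $\Hom(\Gamma,\GL_d)$ is covered by finitely many locally closed subsets of these two kinds. Hence there is an open normal subgroup $G_1\subset G$ that satisfies condition (2) of Definition~\ref{D:adm} for the set $\Sigma_1$ of prime divisors of $N$. By \ref{SS:facts}(ii), the image of $G_1$ in $\prod_{p\nmid N}\bH(\Z_p)$ contains $\prod_{p\notin\Sigma}\bH(\Z_p)$ for some finite $\Sigma\supset\Sigma_1$. Take for $G_0$ the kernel of $G_1\to\prod_{p\in\Sigma\setminus\Sigma_1}\bH(\F_p)$.
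\end{proof}

\section{Chief factors}\label{S:chief}

In this section, \emph{bounded} means bounded in terms of $\Gamma$ alone, and the same applies to implied constants. Since $G$ is finitely generated, it has finitely many open subgroups of bounded index. So these subgroups satisfy (E) with a common exponent, and their abelian quotients have bounded order.

\subsection{Nonabelian factors}

\begin{lemma}\label{L:nonab}
There is $d_1$ such that, for every nonabelian chief factor $M$ of $G$, the group $G/C_G(M)$ has a faithful representation of degree at most $d_1$ over some $\Fbar_\ell$.
\end{lemma}

\begin{proof}
Write $M=T^b$ with $T$ simple, so that $X=G/C_G(M)$ lies in $\Aut T\wr S_b$. Then
$$
|T|^b\le m(X)^k\le\bigl(m(S_b)\,|T|^2\bigr)^k ,
$$
so $b$ is bounded by \ref{SS:facts}(v). The normalizer of one factor has index $b$ and induces a group $Y$ with $T\subset Y\subset\Aut T$, and $X$ embeds in $Y\wr S_b$. It suffices to find a faithful representation of $Y$ of bounded degree. We may assume that $|T|$ is large.

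Property (E) for the normalizer gives $|T|\le m(\Aut T)^{O(1)}$. This excludes large alternating groups. If $T$ is a classical group with natural module $\F_q^n$ and $n$ is large, then $|T|\ge q^{n^2/8}$, whereas $m(\Aut T)\le q^n|\Out T|\le q^{3n}$. So $T$ is of Lie type and of bounded rank. Its group of inner-diagonal automorphisms then has a faithful representation of bounded degree in the defining characteristic. By \ref{SS:facts}(iii) and (Fab), this group meets $Y$ in a subgroup of bounded index, and we induce from that subgroup to $Y$.
\end{proof}

Taking a $d_1$-admissible pair, we obtain the following consequence.

\begin{cor}\label{C:factors}
Apart from finitely many isomorphism types, every nonabelian composition factor of $G$ is a composition factor of\/ $\bL(\F_\ell)$ for some prime $\ell\nmid N$.
\end{cor}

It also follows that the alternating sections of $G$ have bounded degree. Indeed, each is a section of a composition factor, hence of a finite subgroup of some $\GL_{d_1}(\Fbar_\ell)$, and for a prime $r\in\{2,3\}\setminus\{\ell\}$ the $r$-subgroups of the latter group need only boundedly many generators.

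\subsection{Abelian factors}

\begin{lemma}\label{L:ab}
There is $d_2$ with the following property. Let $p$ be a prime, let $V$ be a finite simple $\F_pG$-module, and let $X$ be the image of $G$ in $\GL(V)$. If
\begin{equation}\label{E:ineq}
|V|\le\bigl(p\cdot m(X)\bigr)^k,
\end{equation}
then $\dim_{\F_p}V\le d_2$.
\end{lemma}

\begin{proof}
The module $V$ is induced from a primitive simple module $V_1$ for an open subgroup of some index $b$. Let $Y$ be the image of this subgroup in $\GL(V_1)$. Then $X\subset Y\wr S_b$, so (\ref{E:ineq}) gives
\begin{equation}\label{E:ineq2}
|V_1|^b\le\bigl(p\cdot m(S_b)\,|Y|\bigr)^k .
\end{equation}
By \ref{SS:facts}(v) we have $|Y|\le|V_1|^{O(1)}$. Since $p\le|V_1|$, it follows that $b$ is bounded.

Let $Z$ be a maximal abelian normal subgroup of $Y$, and let $Y_0=C_Y(Z)$. By primitivity, $V_1$ is homogeneous for every normal subgroup of $Y$. So $\F_p[Z]$ is a field $\F_q$, the group $Z$ is cyclic, and $Y_0\subset\GL_n(\F_q)$, where $q^n=|V_1|$. The quotient $Y/Y_0$ embeds in $\operatorname{Gal}(\F_q/\F_p)$, so it has bounded order by (Fab).

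We estimate $|Y_0|$ through the generalized Fitting subgroup $F^*$ of $Y_0$. By maximality, $Z$ contains every abelian subgroup of $Y_0$ that is normal in $Y$. Hence $Z(F^*)=Z$, and the Fitting subgroup $F$ of $Y_0$ has centre $Z$ and class at most $2$. Representatives of $F/Z$ are then linearly independent in $M_n(\F_q)$, because $F$ acts on them by conjugation through distinct characters. So $[F:Z]\le n^2$.

An absolutely irreducible constituent of $V_1$ for $F^*$ is faithful, and decomposes as a tensor product with a factor of degree at least $2$ for each component of $Y_0$. So $Y_0$ has at most $\log_2n$ components. Since $b$ is bounded, Corollary~\ref{C:factors} shows that the simple quotient of each component either has bounded order or is a factor of some $\bL(\F_\ell)$. In the second case $\ell=p$ or $\ell\le2n+1$, by \ref{SS:facts}(iv). In all cases the simple quotient has order at most $(pn)^{O(1)}$. Thus $F^*/Z$ has order at most $(pn)^{O(\log2n)}$, and it is generated by $O(\log2n)$ elements.

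The group $Y_0/Z$ acts faithfully on $F^*$, and the automorphisms of $F^*$ that are trivial on $Z$ and on $F^*/Z$ number at most $|\Hom(F^*/Z,Z)|\le|F^*/Z|$. Therefore $|Y_0/Z|\le(pn)^{O((\log2n)^2)}$. Since $p\le q$ and $|Z|<q$, inequality (\ref{E:ineq2}) gives
$$
q^n\le(qn)^{O((\log2n)^2)} ,
$$
so $n$ is bounded.

Inducing the representation $\F_q^n$ from the preimage of $Y_0$ to $G$, we get a faithful representation of $X$ of bounded degree over $\Fbar_p$. By Proposition~\ref{P:adm}, $|X|\le p^{O(1)}$. Now (\ref{E:ineq}) gives $|V|\le p^{O(1)}$.
\end{proof}

\begin{cor}\label{C:Frattini}
Let $(G_0,\Sigma)$ be $d$-admissible, where $d\ge\max(d_1,d_2+1)$. Then the kernel $C$ of $G_0\to\prod_{p\notin\Sigma}\bH(\Z_p)$ is contained in $\Phi(G)$.
\end{cor}

\begin{proof}
Every representation of $G$ of degree at most $d$ over any $\Fbar_p$ is trivial on $C$. Let $X$ be the quotient of $G$ by the core of a maximal open subgroup. We must show that $C$ has trivial image in $X$.

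If $X$ has an abelian minimal normal subgroup $V$, then $X=V\rtimes X_0$ with $X_0$ faithful and irreducible on $V$. Inequality (\ref{E:ineq}) holds for $V$ and $X_0$ by Lemma~\ref{L:E}(b), so $X$ embeds in $\GL_{d_2+1}(\F_p)$. Otherwise, the centralizers of the minimal normal subgroups of $X$ intersect trivially, and Lemma~\ref{L:nonab} applies.
\end{proof}

Inequality (\ref{E:ineq}) is not directly available for a Frattini factor. For these we use the following alternative.

\begin{lemma}\label{L:dich}
Let $E$ be a quotient of $G$, let $V$ be a minimal normal subgroup of $E$ that is a finite elementary abelian $p$-group, and put $D=C_E(V)/V$. Then either $\dim V\le d_2$, or the $E$-module $V$ is a quotient of $H_2(D,\F_p)$.
\end{lemma}

\begin{proof}
Put $\widetilde D=C_E(V)$ and $M=H_1(\widetilde D,\F_p)=\widetilde D/\widetilde D^p[\widetilde D,\widetilde D]$. There is an exact sequence of $E$-modules
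$$
H_2(D,\F_p)\longrightarrow V\longrightarrow M .
$$
Since $V$ is simple, either the first map is surjective or the second is injective. In the latter case, Lemma~\ref{L:E}(b) gives $|V|\le|M|\le\bigl(p\cdot m(E/\widetilde D)\bigr)^k$, and Lemma~\ref{L:ab} applies.
\end{proof}

\section{Proofs of the main results}\label{S:main}

\subsection{Main argument}
We need the following statement, which concerns only $\bH$. Its proof occupies Section~\ref{S:ext}.

\begin{thm}\label{T:ext}
For every $c$ there is $e$ such that the following holds for all sufficiently large primes $p$. If
$$
1\to V\to E\to\bH(\Z_p)\to1
$$
is an extension of profinite groups, where $V$ is a simple $\F_p\bH(\Z_p)$-module of dimension at most $c$, then $E$ has a representation of degree at most $e$ over $\F_p$ that is nontrivial on $V$.
\end{thm}

\begin{prop}\label{P:main}
There are an open subgroup $G_0\subset G$ and a finite set of primes $\Sigma$ such that
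$$
G_0\simeq\prod_{p\in\Sigma}C_p\times\prod_{p\notin\Sigma}\bH(\Z_p),
$$
where each $C_p$ is a pro-$p$ group, and the projection to the second product is induced by $\rho$.
\end{prop}

\begin{proof}
We first fix the constants. Let $p\nmid N$, and let $D$ be a subgroup of $\bH(\Z_p)$ that contains the kernel of reduction modulo $p$. A Sylow pro-$p$ subgroup of $D$ is an extension of a group of order at most $p^h$ by a uniform group of dimension $h$. By \ref{SS:facts}(i) and the Hochschild--Serre spectral sequence,
\begin{equation}\label{E:beta}
\dim H_2(D,\F_p)\le\beta ,
\end{equation}
where $\beta$ depends only on $h$. Put $c=\max(d_2,\beta)$, let $e$ be given by Theorem~\ref{T:ext}, and put $d=\max(d_1,c+1,e)$.

Choose a $d$-admissible pair $(G_0,\Sigma)$, and let $C$ be the kernel of $G_0\to\prod_{q\notin\Sigma}\bH(\Z_q)$. Then $C$ is normal in $G$, and
\begin{equation}\label{E:GmodC}
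G/C=F\times\prod_{q\notin\Sigma}\bH(\Z_q),\qquad F\simeq G/G_0 .
\end{equation}
By Corollary~\ref{C:Frattini}, $C$ is pronilpotent. We write $C=\prod_pC_p$, where $C_p$ is its Sylow pro-$p$ subgroup.

We will use two facts about a normal subgroup $Y$ of a product $\prod_{q\in\Pi}\bH(\Z_q)$, where $\Pi$ is a set of primes disjoint from $\Sigma\cup\{p\}$. Let $\overline Y$ be its image in $\prod_{q\in\Pi}\bL(\F_q)$.
\begin{enumerate}
\item[(A)] $H_j(Y,\F_p)=H_j(\overline Y,\F_p)$ for all $j$, because the kernel of $Y\to\overline Y$ has order prime to $p$.
\item[(B)] $\overline Y$ is the direct product of some of the quasisimple factors of $\prod_{q\in\Pi}\bL(\F_q)$ and a central subgroup of the product of the other factors. This holds because $\overline Y$ either contains or centralizes each factor.
\end{enumerate}
In particular, by \ref{SS:facts}(iii), the whole product has trivial $\F_p$-homology and cohomology in degrees $1$ and $2$.

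\step{1}{$C_p=1$ for all sufficiently large $p$.}
Let $p\notin\Sigma$ be prime to $|F|$ and to the order of the centre of $\bL$, and large enough for Theorem~\ref{T:ext}. Suppose that $C_p\neq1$. Then $G$ has a chief factor $V=C/C'$ that is an elementary abelian $p$-group. Put $E=G/C'$. By (\ref{E:GmodC}),
$$
E/V=\bH(\Z_p)\times Z,\qquad\text{where } Z=F\times Z'\text{ and } Z'=\prod_{q\notin\Sigma\cup\{p\}}\bH(\Z_q).
$$

We claim that $\dim V\le c$. Let $D=C_E(V)/V$ and $Y=D\cap Z$. The subgroup $Y\cap Z'$ has index prime to $p$ in $Y$. By (A), (B), \ref{SS:facts}(iii) and the choice of $p$, we get $H_1(Y,\F_p)=H_2(Y,\F_p)=0$. Hence $H_2(D,\F_p)=H_2(D/Y,\F_p)$. The group $D/Y$ is a subgroup of $\bH(\Z_p)$ containing the kernel of reduction modulo $p$. So the claim follows from (\ref{E:beta}) and Lemma~\ref{L:dich}.

Since $c\le d$, admissibility shows that $Z'$ acts trivially on $V$. Therefore $H^1(Z,V)=H^2(Z,V)=0$, and inflation gives an isomorphism
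$$
H^2\bigl(\bH(\Z_p),V^Z\bigr)\simeq H^2(E/V,V).
$$
The extension $E$ does not split, because $V\subset\Phi(E)$. So $V^Z\neq0$, and hence $V^Z=V$. Thus $E$ is the pullback of an extension $E_1$ of $\bH(\Z_p)$ by $V$, and $E$ maps onto $E_1$, injectively on $V$. By Theorem~\ref{T:ext}, $G$ has a representation of degree at most $e\le d$ over $\F_p$ that is nontrivial on $C$. This contradicts admissibility.

\medbreak
We now enlarge $\Sigma$ so that it contains all $p$ with $C_p\ne1$. This replaces $C$ by an extension of a product of pro-$p$ groups, one for each added prime $p$, by the old $C$. Corollary~\ref{C:Frattini} applies to the new pair as well. So we may assume that $C=\prod_{p\in\Sigma}C_p$.

\step{2}{For each $p\in\Sigma$, there is a homomorphism $G_0\to C_p$ that is the identity on $C_p$.}
We work modulo $\prod_{q\ne p}C_q$. Let $X$ be the image of $G_0$, so that
$$
X/C_p=Z,\qquad\text{where now } Z=\prod_{q\notin\Sigma}\bH(\Z_q).
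$$
The group $O=O^p(X)$ maps onto $Z$, because $H_1(Z,\F_p)=0$. It suffices to show that $O\cap C_p=1$, since then $X=C_p\times O$.

Suppose not. Then $G$ has a chief factor $V=(O\cap C_p)/C'$. Let $E$ be the corresponding quotient of $G$, in which $V$ is a minimal normal subgroup. We identify $Z$ with the normal subgroup $O/(O\cap C_p)$ of $E/V$.

We claim that $Z$ acts trivially on $V$. If $\dim V\le d_2$, this follows from admissibility, since $p\in\Sigma$. Otherwise, by Lemma~\ref{L:dich}, $V$ is a quotient of $H_2(D,\F_p)$, where $D=C_E(V)/V$. Put $Y=D\cap Z$. Then $Z$ centralizes $D/Y$. By (B), it acts on $\overline Y$ by inner automorphisms of $\overline Y$, so by (A) it acts trivially on each $H_j(Y,\F_p)$. Hence $Z$ acts trivially on all the terms $H_i\bigl(D/Y,H_j(Y,\F_p)\bigr)$ of the Hochschild--Serre spectral sequence. So $H_2(D,\F_p)$ has a finite filtration by $E$-submodules with $Z$ acting trivially on the factors. As $V$ is simple, the claim follows.

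Thus $O/C'$ is a central extension of $Z$ by $V$. Since $H^2(Z,\F_p)=0$, it is isomorphic to $V\times Z$. This is impossible, because $O$ has no nontrivial $p$-quotient.

\medbreak
The homomorphisms from Step 2 combine to a retraction $G_0\to C$. So $G_0\simeq C\times G_0/C$, as required.
\end{proof}

\subsection{Proofs of Theorems \ref{T:1} and \ref{T:2}}
The implication (\ref{T:2-BG})$\Rightarrow$(\ref{T:2-E}) is clear.

Assume (\ref{T:2-E}). We pass to the subgroup of finite index given by Proposition~\ref{P:hull} and apply Proposition~\ref{P:main}. By Lemma~\ref{L:E} and \ref{SS:facts}(i), each $C_p$ embeds in some $\GL_n(\Z_p)$. By Proposition~\ref{P:hull}, there is an open subgroup $G_1\subset G_0$ such that, for every $p\in\Sigma$, the projection to $C_p$ is given by $r_p\circ\rho$ on the preimage of $G_1$ in $\Gamma$, where $r_p$ is an algebraic representation of $\bH_{\Q_p}$. Moreover, the image of $G_1$ is open in $r_p(\bH)(\Q_p)$. We may shrink $G_1$ so that it is a product of open subgroups of the factors in Proposition~\ref{P:main}. Its preimage $\Delta$ in $\Gamma$ has $\widehat\Delta=G_1$, which proves (\ref{T:2-CSP}).

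Assume (\ref{T:2-CSP}). The groups $\Delta_p$ embed in $\GL_n(\Z_p)$ with $n$ independent of $p$, so $\widehat\Delta$ embeds in $\GL_n(\widehat\Z)$. Inducing to $\widehat\Gamma$ gives (\ref{T:2-adelic}). Finally, (\ref{T:2-adelic})$\Rightarrow$(\ref{T:2-BG}) is the theorem of \cite{LP} that finitely generated closed subgroups of $\GL_n(\widehat\Z)$ are boundedly generated.

Under (\ref{T:2-CSP}), the kernel of $\Delta\to\widehat\Delta$ is the kernel of $\rho$. So the image of $\Gamma$ in $\widehat\Gamma$ has a finite-index subgroup isomorphic to $\rho(\Delta)$, and is therefore linear over $\Q$. This proves Theorem~\ref{T:2}. Theorem~\ref{T:1} follows, because a finitely generated subgroup of $\GL_n(\Q)$ lies in some $\GL_n(\Z[1/N])$. \qed

\subsection{Proof of Corollary \ref{C:CSP}}
The group $\Gamma=\bG(\cO_S)$ is finitely generated. By Margulis' normal subgroup and superrigidity theorems \cite[Ch.~VIII]{Mar}, it has (Fab), and every representation of a finite-index subgroup in characteristic zero virtually extends to an algebraic representation of $\mathrm R_{K/\Q}\bG$. So in Proposition~\ref{P:hull}, and hence in condition (\ref{T:2-CSP}), we may take $\bH=\mathrm R_{K/\Q}\bG$ and let $\rho$ be the inclusion.

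Each $\bH_p$ is then the quotient of $\prod_{v\in J_p}\mathrm R_{K_v/\Q_p}\bG$ by a finite central subgroup, for some set $J_p$ of places above $p$. Since $\Delta_p$ is compact, $\Delta$ is bounded in $\bG(K_v)$ for $v\in J_p$. But $\Delta$ is a lattice in $\prod_{v\in S}\bG(K_v)$, so it is unbounded in every noncompact factor. Hence $J_p\cap S=\varnothing$, and each map $\Delta\to\Delta_p$ is continuous for the $S$-congruence topology. The congruence kernel therefore meets the open subgroup $\widehat\Delta=\prod_p\Delta_p$ of $\widehat\Gamma$ trivially, so it is finite. \qed

\section{Proof of Theorem \ref{T:ext}}\label{S:ext}

\subsection{A lemma on $p$-th powers}

\begin{lemma}\label{L:powers}
Let $P$ be a pro-$p$ group, and let $V$ be a finite central subgroup of exponent $p$. Assume that $P_0=P/V$ is torsion-free and $[P_0:P_0^p]<p^{p-1}$. Then $V\cap P^p=1$.
\end{lemma}

\begin{proof}
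Factoring out each hyperplane of $V$ in turn, we may assume that $|V|=p$. Then $[P:P^p]<p^p$. By \ref{SS:facts}(vi) and compactness, every element of $P^p$ has the form $x^p$. If $x^p\in V$, then $x\in V$ because $P_0$ is torsion-free, and so $x^p=1$.
\end{proof}

\subsection{The semisimple part}
The finite groups $\bL(\F_p)$ do have nonsplit extensions by small modules, such as $\bL(\Z/p^2\Z)$. The next result says that all of these split over $\bL(\Z_p)$. Its proof follows Lazard's method of passing to the Lie algebra of a Sylow subgroup \cite{Laz}.

\begin{prop}\label{P:H2}
Fix $c$. For all sufficiently large $p$, we have $H^2\bigl(\bL(\Z_p),W\bigr)=0$ for every $\F_p\bL(\Z_p)$-module $W$ of dimension at most $c$.
\end{prop}

We begin with a computation in characteristic zero. Let $\bB\supset\bT$ be a Borel subgroup and a maximal torus of $\bL$ over the base under consideration. Let $\mathfrak l$, $\mathfrak b$, $\mathfrak t$ be the corresponding Lie algebras, and let $\mathfrak n$ be the Lie algebra of the unipotent radical of $\bB$. Put
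$$
\mathfrak a=\mathfrak n\ltimes(\mathfrak l/\mathfrak n),
$$
where $\mathfrak l/\mathfrak n$ is an abelian ideal. We regard an $\bL$-module as an $\mathfrak a$-module by letting this ideal act trivially.

\begin{lemma}\label{L:Lie}
Over $\mathbb C$, we have $H^2(\mathfrak a,W)^{\bT}=0$ for every irreducible $\bL$-module $W$.
\end{lemma}

\begin{proof}
The Killing form identifies $(\mathfrak l/\mathfrak n)^*$ with $\mathfrak b$. By the Hochschild--Serre spectral sequence, it suffices to show that the groups
$$
H^i(\mathfrak n,\Lambda^j\mathfrak b\otimes W)^{\bT}=H^i(\bB,\Lambda^j\mathfrak b\otimes W)
$$
vanish when $i+j=2$. The homogeneous bundle on $\bL/\bB$ associated with $\mathfrak n$ is the cotangent bundle, so by \cite{Bott}
\begin{equation}\label{E:Bott}
H^i(\bB,\Lambda^s\mathfrak n\otimes W)=\bigl(H^i(\bL/\bB,\Omega^s)\otimes W\bigr)^{\bL}.
\end{equation}
The group $\bL$ acts trivially on $H^i(\bL/\bB,\Omega^s)$. This space is zero unless $i=s$, and it has dimension $\dim\mathfrak t$ when $i=s=1$.

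The $\bB$-module $\Lambda^j\mathfrak b$ has a filtration with factors $\Lambda^s\mathfrak n\otimes\Lambda^{j-s}(\mathfrak b/\mathfrak n)$, and $\bB$ acts trivially on $\mathfrak b/\mathfrak n$. So (\ref{E:Bott}) proves the lemma when $W$ is nontrivial.

Let $W=\mathbb C$. Then $H^1(\bB,\mathbb C)=H^2(\bB,\mathbb C)=0$ by (\ref{E:Bott}). Since $\mathfrak b^{\bB}=0$, there is an exact sequence
$$
0\to\mathfrak b/\mathfrak n\to H^1(\bB,\mathfrak n)\to H^1(\bB,\mathfrak b)\to0 ,
$$
and comparing dimensions gives $H^1(\bB,\mathfrak b)=0$. Finally, a $\bB$-invariant element of $\Lambda^2\mathfrak b$ lies in $\Lambda^2\mathfrak t$. It is killed by the root vector $e_\alpha$ only if its contraction with $\alpha$ is zero. The positive roots span $\mathfrak t^*$, so the element is zero.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:H2}]
We may assume that $W$ is simple, so that it is a module for $\bL(\F_p)$. Choose $\bB\supset\bT$ over $\Z_p$, which is possible by Lang's theorem and smoothness. Let $T\subset\bT(\Z_p)$ be the lift of $\bT(\F_p)$, a group of order prime to $p$. Let $K_j$ be the kernel of $\bL(\Z_p)\to\bL(\Z/p^j\Z)$. Let $I$ be the preimage in $\bL(\Z_p)$ of the unipotent radical of $\bB(\F_p)$. This is a Sylow pro-$p$ subgroup.

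Put $\mathfrak i=\mathfrak n+p\mathfrak l$. For large $p$, the logarithm in a fixed faithful representation of $\bL$ maps $I$ onto $\mathfrak i$, and for $j\le4$ it identifies $\mathfrak i/p^j\mathfrak l$ with the Lazard correspondent of $I/K_j$. We have a $T$-equivariant isomorphism of Lie algebras
$$
\mathfrak i/p\mathfrak i\simeq\mathfrak a\otimes\F_p ,
$$
in which the image of $p\mathfrak l$ corresponds to the abelian ideal.

\step{1}{$H^2(\mathfrak i/p\mathfrak i,W)^T=0$ for large $p$.}
By Steinberg's theorem \cite{St}, $W\otimes\Fbar_p$ is a sum of irreducible $\bL$-modules with $p$-restricted highest weights $\lambda$. Such a module has dimension at least $\langle\lambda,\alpha^\vee\rangle+1$ for each simple root $\alpha$. So $\lambda$ lies in a finite set that does not depend on $p$. For large $p$, these modules are the reductions of the irreducible modules in characteristic zero, and the action of $\mathfrak i$ obtained by taking logarithms is the action of $\mathfrak a$ defined above.

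The weights of the corresponding cochain complexes also lie in a fixed finite set. The characters of $\bT$ that are trivial on $\bT(\F_p)$ are those in the image of $p\varphi-1$, where $\varphi$ is an isometry of the character lattice. So for large $p$ the $T$-invariant cochains are exactly the cochains of weight zero. The complex of these cochains is the reduction modulo $p$ of a fixed finite complex in characteristic zero, whose second cohomology vanishes by Lemma~\ref{L:Lie}. The same is then true of the reduction for all large $p$.

\step{2}{Every extension $1\to W\to E\to\bL(\Z_p)\to1$ splits.}
Let $P$ be the preimage of $K_1$. Then $W$ is central in $P$, and $W\cap P^p=1$ by Lemma~\ref{L:powers}. Also, $P^p$ maps onto $K_1^p=K_2$. So $\overline E=E/P^p$ is an extension of $\bL(\Z/p^2\Z)$ by $W$, and $E$ is its pullback.

Let $S\subset\overline E$ be the preimage of $I/K_2$. Its order is at most $p^{c+2h}$, so its class is less than $p$. By the Schur--Zassenhaus theorem, $T$ lifts to a subgroup of $\overline E$, and this subgroup normalizes $S$. The Lazard correspondence gives a $T$-equivariant extension of Lie rings
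$$
0\to W\to\mathfrak s\to\mathfrak i/p^2\mathfrak l\to0 .
$$
Since $\mathfrak i$ is a free $\Z_p$-module, the projection $\mathfrak i\to\mathfrak i/p^2\mathfrak l$ lifts to a linear map $\sigma\colon\mathfrak i\to\mathfrak s$. Averaging over $T$, we may assume that $\sigma$ is equivariant. Then
$$
(x,y)\mapsto[\sigma x,\sigma y]-\sigma[x,y]
$$
takes values in $W$, so it is a $T$-invariant $2$-cocycle on $\mathfrak i/p\mathfrak i$. By Step 1, we can modify $\sigma$ by a linear map into $W$ so that it becomes a homomorphism of Lie rings.

Since $p^3\mathfrak s=0$, the map $\sigma$ factors through $\mathfrak i/p^4\mathfrak l$. By the Lazard correspondence, it defines a homomorphism $I/K_4\to S$ that lifts the projection to $I/K_2$. So $E$ splits over $I$. Restriction to a Sylow pro-$p$ subgroup is injective on $H^2\bigl(\bL(\Z_p),W\bigr)$, so $E$ splits.
\end{proof}

\subsection{Conclusion of the proof}
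Let $E$ and $V$ be as in Theorem~\ref{T:ext}, put $c'=c+h$, and let $P\subset E$ be the preimage of $\bU(\Z_p)$. This is a normal pro-$p$ subgroup, so it centralizes $V$. The group $\bU(\Z_p)$ is an iterated extension of at most $h$ copies of $\Z_p$. So it is torsion-free, and $[\bU(\Z_p):\bU(\Z_p)^p]\le p^h$. For large $p$, Lemma~\ref{L:powers} shows that $V$ embeds in $\overline P=P/P^p$, which has exponent $p$ and order at most $p^{c'}$.

The group $E/P^p$ is an extension of $\bL(\Z_p)$ by $\overline P$. Applying Proposition~\ref{P:H2} successively to its chief factors inside $\overline P$, we obtain
$$
E/P^p\simeq\overline P\rtimes\bL(\Z_p)
$$
for all large $p$. Let $J$ be the augmentation ideal of $\F_p[\overline P]$. The semidirect product acts on $\F_p[\overline P]/J^{c'+1}$, with $\overline P$ acting by left multiplication and $\bL(\Z_p)$ by conjugation. By \ref{SS:facts}(vii), this representation is faithful on $\overline P$, and in particular on $V$. Since $\overline P$ is generated by at most $c'$ elements, its degree is at most
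$$
e=1+c'+\cdots+(c')^{c'},
$$
which does not depend on $p$. This proves Theorem~\ref{T:ext}. \qed

\end{document}
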